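\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\bigtriangleup}
\newcommand{\M}{\mathcal M}
\newcommand{\Nb}{\overline N}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ord}{\operatorname{ord}}
\allowdisplaybreaks

\begin{document}
\title[The Second Main Theorem for moving targets]{The Second Main Theorem for moving targets in the hyperbolic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Second Main Theorem, with ramification term, for holomorphic maps from a disc to a compact Riemann surface and arbitrary moving targets. It has no loss $\epsilon T_f$, which is new even on the plane, and it gives the sharp defect relation for small targets. Examples show that the error caused by the motion of the targets has the optimal order. We also obtain Vojta's height inequality for curves over complex function fields with $\epsilon=0$.
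\end{abstract}
\maketitle

\section{Introduction}

Nevanlinna \cite{Nev} proved the Second Main Theorem for constant values and asked whether it remains true for functions of slower growth. Osgood \cite{Os} and Steinmetz \cite{St} obtained a version without ramification term. The full answer is due to Yamanoi \cite{Y1}: for distinct meromorphic functions $f,a_1,\dots,a_q$ on $\C$ and $\epsilon>0$,
\begin{equation}\label{yam}
(q-2-\epsilon)T_f(r)\le\sum_j\Nb_f(r,a_j)+C(q,\epsilon)\sum_jT_{a_j}(r)+o(T_f(r))
\end{equation}
outside an exceptional set. Yamanoi and McQuillan \cite{McQ} also proved the corresponding statement for families of curves, and its algebraic analogue, Vojta's $1+\epsilon$ conjecture \cite{Vo}. See \cite{Ga} and \cite{Ch}.

Let $\D(R)$ be the disc of radius $R\le\infty$, and let $M$ be a compact Riemann surface of genus $g$. Ru and Sibony \cite{RS} attached to a holomorphic map $f:\D(R)\to M$ its {\bf growth index}
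$$c_f=\inf\Big\{c>0\ \Big|\ \int^R\exp(cT_f(r))\,dr=\infty\Big\}.$$
Their Second Main Theorem \cite[Theorem 1.2]{RS} treats constant targets and bounds the sum of the defects by $2-2g+c_f$. For moving targets and truncated counting functions, the best result on a disc that we know is due to Quang \cite{Q}, who points out that Yamanoi's method does not apply there. For five small functions he bounds $2T_f$ by $\sum\Nb_f(r,a_j)+(19c_f+\epsilon)T_f$, whereas the expected left side is $3T_f$ and the expected coefficient is $c_f$. Nadi \cite{Na} has sharp estimates of another kind for rational targets on the disc.

In this paper we extend the theorem of Ru and Sibony to moving targets, with the expected coefficients. At the same time we remove the $\epsilon$ from (\ref{yam}).

We fix the notation. Let $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\db$, let $dA$ be Lebesgue measure, and let $\M_r(u)$ be the mean of $u$ on $|z|=r$. Characteristic and counting functions are integrated from $r_0=R/2$ (from $r_0=1$ if $R=\infty$). For instance
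$$T_f(r)=\int_{r_0}^r\frac{dt}t\int_{|z|<t}f^*\omega,$$
where $\omega$ is a positive form of mass $1$ on $M$. For a holomorphic map $a\not\equiv f$ put $m_f(r,a)=\M_r(\log^+1/\mathrm{dist}(f,a))$. The functions $N_f(r,a)$ and $\Nb_f(r,a)$ count the solutions of $f=a$ with and without multiplicity. Given targets $a_1,\dots,a_q$, the function $N_{f,\rm ram}$ is $\sum_j(N_f-\Nb_f)(r,a_j)$, plus the counting function of the zeros of $d(f,a_1,\dots,a_q)$ at which $f\ne a_j$ for all $j$. For constant targets this is the usual ramification term.

Throughout, $\gamma$ is a continuous function on $[r_0,R)$ with $\inf r\gamma(r)>0$. The sign $\|$ means that an inequality holds outside a set $E$ with $\int_E\gamma\,dr<\infty$. In each statement $T$ is the total characteristic of the maps involved. It is assumed to be unbounded, and
$$\Lambda(r)=\log(3+r\gamma(r))+\log(3+T(r)).$$

We now state the results.

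\begin{theorem}[The Second Main Theorem]\label{A}
Let $f,a_1,\dots,a_q:\D(R)\to M$ be distinct holomorphic maps. Put $T_a=\sum_jT_{a_j}$ and $T=T_f+T_a$. Then
\begin{multline*}
\sum_{j=1}^qm_f(r,a_j)+(2g-2)T_f(r)+N_{f,\rm ram}(r)\\
\le\log\gamma(r)+CT_a(r)+C\sqrt{T_a(r)\Lambda(r)}+O\big(\log(T(r)\Lambda(r))\big)\quad\|.
\end{multline*}
The constant $C$ is independent of $f$ and $r$. If $T_a$ is unbounded, it depends only on $M$ and $q$.
\end{theorem}

\noindent{\bf Remarks}. (a) For constant targets and $\gamma=\exp((c_f+\epsilon)T_f)$, the right side is $(c_f+\epsilon)T_f+O(\log T_f)$. So the theorem contains \cite[Theorem 1.2]{RS}.

(b) For $M=\PP^1$, $R=\infty$ and $\gamma=1$, the inequality $2\sqrt{T_a\Lambda}\le T_a+\Lambda$ gives
$$(q-2)T_f(r)\le\sum_j\Nb_f(r,a_j)+C_q\sum_jT_{a_j}(r)+O(\log(rT(r)))$$
outside a set of finite length. This is (\ref{yam}) with $\epsilon=0$ and the classical error term.

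\begin{theorem}\label{def}
Let $f:\D(R)\to M$ be non-constant with $c_f<\infty$, and let $a_1,\dots,a_q$ be distinct maps with $T_{a_j}=o(T_f)$. Then
$$\sum_{j=1}^q\Big(1-\limsup_{r\to R}\frac{\Nb_f(r,a_j)}{T_f(r)}\Big)\le2-2g+c_f.$$
\end{theorem}

One might expect the square root in Theorem \ref{A} to be removable. It is not, and its order is optimal. We write $\ell(r)=\log\frac1{1-r}$.

\begin{theorem}\label{sharp}
There are constants $c,C>0$ with the following property. For every large integer $n$ there are distinct meromorphic functions $f,a_1,\dots,a_4$ on $\D(1)$ such that $T_f\asymp\ell$, $T_a\le C\ell/n+O(1)$, and
$$2T_f(r)-\sum_{j=1}^4\Nb_f(r,a_j)\ge\Big(1+\frac c{\sqrt n}\Big)\ell(r)-O(1).$$
\end{theorem}

Theorem \ref{A} is a case of a result in which the Riemann surface moves too. By a {\bf family of pointed curves} we mean a flat morphism $\pi:X\to B$ of projective varieties, together with a sum $D$ of disjoint sections, such that:
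\begin{itemize}
\item $B$ is smooth and the fibers are connected nodal curves;
\item the fibers are smooth outside a simple normal crossing divisor $\Sigma\subset B$;
\item $D$, which may be zero, avoids the nodes.
\end{itemize}
Put $L=\omega_{X/B}(D)$ and $X^0=X\setminus(D\cup\pi^{-1}\Sigma)$. The family is {\bf stable} if $L$ is ample on the fibers. Let $F:\D(R)\to X$ be holomorphic, with image meeting $X^0$, and let $a=\pi\circ F$. We denote by $T$ and $T_a$ the characteristics of $F$ and $a$ for fixed positive forms. The function $N_0$ counts the zeros of $dF$ in $F^{-1}(X^0)$.

\begin{theorem}\label{fam}
For any family of pointed curves,
$$T_{F,L}(r)+N_0(r)\le\Nb_F(r,D)+\log\gamma+CT_a+C\sqrt{T_a\Lambda}+O(\log(T\Lambda))\quad\|.$$
Here $C$ depends only on the family and on $a$, and only on the family if $T_a$ is unbounded.
\end{theorem}

For stable families the term $CT_a$ can be replaced by a plain count of the degenerate fibers.

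\begin{theorem}\label{B}
Suppose that the family is stable, and let $\Nb(r)$ count the points of $F^{-1}(X\setminus X^0)$ without multiplicity. Then
$$T_{F,L}(r)\le\Nb(r)+O\Big(\sqrt{\Nb(r)\Lambda(r)}+\Lambda(r)\Big)\quad\|.$$
\end{theorem}

\begin{corollary}\label{expl}
Let $f,a_1,\dots,a_q$, $q\ge3$, be distinct meromorphic functions on $\D(R)$. Let $\Nb_f(r)$ count once each point where $f$ equals some $a_j$. Then
$$(q-2)\Big(T_f(r)-\sum_jT_{a_j}(r)\Big)\le\Nb_f(r)+O\big(\sqrt{T\Lambda}+\Lambda\big)\quad\|.$$
\end{corollary}

The error in these two statements is $o(T)$ for $R=\infty$ and $\gamma=1/r$, and also for $R=1$ and $\gamma=1/(1-r)$ when $T/\ell\to\infty$. On a compact curve there is no error at all.

\begin{theorem}\label{alg}
Suppose that the family is stable. Let $Y$ be a compact Riemann surface and $F:Y\to X$ a holomorphic map whose image meets $X^0$. Then
$$\deg F^*L\le\max\{0,\ 2g(Y)-2+\#F^{-1}(X\setminus X^0)\}.$$
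\end{theorem}

\noindent{\bf Remarks}. (a) Consider a relatively minimal semistable fibration of genus $h\ge2$ over a curve $B$, with $s$ singular fibers. If $Y$ has degree $d\ge1$ over $B$, we get
$$\deg F^*\omega_{X/B}\le\max\{0,\,2g(Y)-2+sd\}.$$
This is Vojta's inequality with $\epsilon=0$ and an explicit constant. For sections, Tan's bound \cite{Tan} is $(2h-1)(2g(B)-2+s)-\omega_{X/B}^2$.

(b) The topological mechanism behind Theorem \ref{alg} is known: it is the Milnor--Wood inequality \cite{Wo} for Nielsen's action on the circle at infinity. Smith \cite{Sm} used this action to study sections of Lefschetz fibrations. For surface bundles the bound is in \cite{Bo} and \cite{BKM}. We have not found the consequence for heights in the literature.

(c) The cleanest conceivable statement would be $T_{F,L}\le\Nb+\log\gamma+o(T)$. It holds in the two cases named after Corollary \ref{expl}. By Theorem \ref{fam} it also holds when $T_a=o(T)$ and $\Lambda=O(T)$. Theorem \ref{sharp} shows that it is false in general (Example 4 below). We have not proved the natural common refinement of Theorems \ref{fam} and \ref{B}, in which $\Nb_F(r,D)+CT_a$ is replaced by $\Nb(r)$. We also do not treat the maps into $\PP^n$, $n\ge2$, considered in \cite{RS}.

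The proof of Theorem \ref{fam} differentiates $F$ along the fibers by means of a non-holomorphic connection. The derivative is almost holomorphic, in the spirit of Vekua's generalized analytic functions \cite{Ve}, and the defect of holomorphy is measured by the speed of $a$ alone. The use of families of pointed curves and of holomorphic motions in this subject goes back to Yamanoi \cite{Y1,Y2}. Working with the derivative of $F$ near the nodes is McQuillan's approach. The weight $\gamma$ is used as in \cite{RS}.

\section{Some examples and applications}

In this section we give the cases of equality, and we deduce the statements on moving targets from those on families.

\medskip
\noindent{\bf Example 1}. Let the $a_j$ be constant, $2g-2+q>0$, and let $f:\D(1)\to M\setminus\{a_1,\dots,a_q\}$ be the universal covering. Classically $(2g-2+q)T_f\sim\ell$. Hence $c_f=2g-2+q$, and equality holds in Theorem \ref{def}. In particular the coefficient of $\log\gamma$ in Theorem \ref{A} cannot be lowered.

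\medskip
\noindent{\bf Example 2}. A finite covering $Y\to M$, unramified outside the $a_j$, gives equality in Theorem \ref{alg} by the Riemann--Hurwitz formula. The Weierstrass function with its four critical values gives asymptotic equality in Theorem \ref{B}. The function $e^z$ with targets $0,\infty,2e^z$ shows that the term $CT_a$ is needed in Theorem \ref{A}.

\medskip
\noindent{\bf Example 3}. Let $B=M[q]$ be the Fulton--MacPherson compactification of the space of $q$ distinct points of $M$, and let $X\to B$ be its universal family \cite{FM}. This is a family of pointed curves. There is a morphism $X\to B\times M$ which is an isomorphism over $B\setminus\Sigma$.

\medskip
\noindent{\it Proof of Theorem \ref{A}, assuming Theorem \ref{fam}.} Lift $(a_1,\dots,a_q,f)$ to a map $F$ into the family of Example 3. By birationality, the two meanings of $T$ agree up to bounded factors and $O(1)$, and so do the two meanings of $T_a$.

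The bundle $L$ differs from the pull-back of $K_M+\sum_j\{f=a_j\}$ by a Cartier divisor lying between $\pm k\pi^*\Sigma$, for some $k$. The First Main Theorem therefore gives
\begin{equation}\label{comp}
T_{F,L}=(2g-2)T_f+\sum_j(m_f+N_f)(r,a_j)+O(T_a)+O(1).
\end{equation}
Moreover $\Nb_F(r,D)\le\sum_j\Nb_f(r,a_j)$. It remains to consider the zeros of $d(f,a_1,\dots,a_q)$ which enter $N_{f,\rm ram}$ but not $N_0$. At such a point $a_i=a_j$ for some $i\ne j$, and the order of the zero is less than the intersection multiplicity of $a_i$ and $a_j$. These points contribute $O(T_a)+O(1)$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{def}.} By the K\"unneth formula, the class of the diagonal of $M\times M$ is represented by $\mathrm{pr}_1^*\omega+\mathrm{pr}_2^*\omega$ plus a sum of products of $1$-forms from the two factors. The Cauchy--Schwarz inequality gives $(m_f+N_f)(r,a_j)=T_f+o(T_f)$.

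Apply Theorem \ref{A} with $\gamma=\exp((c_f+\epsilon)T_f)$. Since $\log r=O(T_f)$, we have $\Lambda=O(T_f)$. Hence
$$\sum_j\big(T_f-\Nb_f(r,a_j)\big)\le(2-2g+c_f+\epsilon+o(1))T_f\quad\|.$$
As $\int^R\gamma=\infty$, this holds along a sequence $r\to R$. Let $\epsilon\to0$. \qed

\medskip
\noindent{\bf Example 4}. The family $\overline M_{0,q+1}\to\overline M_{0,q}$ is stable. Distinct meromorphic functions $a_1,\dots,a_q,f$ define a map $F$ into it, and $F(z)\notin X^0$ only if two of the functions agree at $z$. The argument for (\ref{comp}) gives $T_{F,L}=(q-2)T_f+O(T_a)+O(1)$. For the functions of Theorem \ref{sharp} we get
$$T_{F,L}-\Nb\ge\big(1+c/\sqrt n-C/n\big)\ell-O(1).$$
For large $n$ this disproves the statement in Remark (c) above.

\medskip
\noindent{\it Proof of Corollary \ref{expl}, assuming Theorem \ref{B}.} In Example 4, $L$ is generated by the forms $d\log\frac{w-a_i}{w-a_j}$ on the fibers \cite{Ka}. Take reduced representations and write $(u,v)=u_0v_1-u_1v_0$. Then $T_{F,L}$ is, up to $O(1)$, the characteristic of the curve with homogeneous coordinates
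$$\Phi_{ij}=(a_i,a_j)\prod_{k\ne i,j}(f,a_k),\qquad i<j.$$
Let $\Pi=\prod_{k<l}(a_k,a_l)$, and let $[\,,]$ be the chordal distance. If $a_i$ is the target nearest to $f$, then $2[f,a_k]\ge[a_i,a_k]$. Therefore
$$\frac{\max|\Phi_{ij}|}{\|f\|^{q-2}\prod_k\|a_k\|}\ge c\prod_{k<l}[a_k,a_l]=\frac{c\,|\Pi|}{\prod_k\|a_k\|^{q-1}}.$$
By Jensen's formula,
$$T_{F,L}\ge(q-2)(T_f-T_a)+N(r,\nu)-O(1),\qquad\nu=\ord\Pi-\min\ord\Phi_{ij}.$$
The first inequality shows that $\nu\ge0$. At a zero of $\Pi$ where $f\ne a_k$ for all $k$, we have $\min\ord\Phi_{ij}=\min\ord(a_i,a_j)$, so $\nu\ge1$ because $q\ge3$. Thus $\Nb(r)\le\Nb_f(r)+N(r,\nu)$, and Theorem \ref{B} concludes the proof. \qed

\section{Holomorphic mappings into families of curves}

\noindent{\bf A. Three lemmas}. For a locally square integrable function $\beta\ge0$ put
$$V(t)=\frac1\pi\int_{|z|<t}\beta^2dA,\qquad T_\beta(r)=\int_{r_0}^rV(t)\frac{dt}t.$$

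\begin{lemma}[Calculus Lemma]\label{calc}
We have
\begin{align*}
\tfrac12\log\M_r(\beta^2)&\le\log\gamma+O\big(\log(3+T_\beta)+\log\Lambda\big)\quad\|,\\
\int_{r_0}^r\M_t(\beta)\,dt&\le C\sqrt{(1+T_\beta)(\Lambda+\log(3+T_\beta))}\quad\|,
\end{align*}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
If $u\ge0$ is nondecreasing and locally absolutely continuous, then $u'/((3+u)\log^2(3+u))$ is integrable. Hence $u'\le\gamma(3+u)\log^2(3+u)\ \|$. Taking $u=T_\beta$ gives $V\le r\gamma(3+T_\beta)^2\ \|$. Taking $u=V$ and using $V'=2r\M_r(\beta^2)$ then gives the first inequality.

For the second, let $w(t)=\log(r/t)+(1+V(r))^{-1}$. Integration by parts gives $\int_{r_0}^rV'w\,dt\le T_\beta(r)+1$. By the Cauchy--Schwarz inequality,
\begin{align*}
\Big(\int_{r_0}^r\M_t(\beta)\,dt\Big)^2&\le\int_{r_0}^rV'w\,dt\int_{r_0}^r\frac{dt}{tw}\\
&\le(1+T_\beta)\log\Big(1+(1+V(r))\log\frac r{r_0}\Big).
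\end{align*}
Use the bound for $V$, together with $\log(r/r_0)\le T^2$ for $r$ near $R$.
\end{proof}

Let $Z\subset\D(R)$ be discrete. A domain $P$ is {\it admissible} if it is obtained from a disc $|z|<t$, whose boundary avoids $Z$, by removing small disjoint discs centered at its points of $Z$.

\begin{lemma}\label{flux}
Let $\Theta$ be a locally integrable real $2$-form. Let $\beta\ge0$ be locally square integrable and continuous off $Z$, and let $u$ be smooth off $Z$. Let $k,n$ be real functions on $Z$. Assume that near each $z_0\in Z$
$$u=O(\log|z-z_0|),\qquad u\le(k(z_0)+o(1))\log|z-z_0|.$$
Assume also that for every admissible $P$
$$\int_P\Theta\le\int_{\partial P}2d^cu+\frac1{2\pi}\int_{\partial P}\beta|dz|+\sum_{z_0\in Z,\ |z_0|<t}n(z_0).$$
Then
$$\int_{r_0}^r\frac{dt}t\int_{|z|<t}\Theta+N(r,k-n)\le\M_r(u)+\int_{r_0}^r\M_t(\beta)\,dt+O(1).$$
\end{lemma}

\begin{proof}
Let $\bar u(\epsilon)$ and $\bar\beta(\epsilon)$ be the means on $|z-z_0|=\epsilon$. This circle contributes $\epsilon(\bar\beta-\bar u')$ to the boundary integrals. We claim that its lower limit as $\epsilon\to0$ is at most $-k(z_0)$.

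If not, $\bar u'\le(k(z_0)-\delta)/\epsilon+\bar\beta$ for some $\delta>0$ and all small $\epsilon$. Since $\beta\in L^2$, we have $\int_\epsilon^{\epsilon_0}\bar\beta=O(|\log\epsilon|^{1/2})$. Integration gives $\bar u(\epsilon)\ge(k(z_0)-\delta+o(1))\log\epsilon$, a contradiction.

Shrinking the small discs along suitable radii, we obtain
$$\int_{|z|<t}\Theta+\sum_{|z_0|<t}(k-n)(z_0)\le t\frac d{dt}\M_t(u)+t\M_t(\beta)$$
for $t$ outside a discrete set. The function $\M_t(u)$ is continuous, so we may divide by $t$ and integrate.
\end{proof}

From now on $\partial$ and $\db$, applied to functions on the disc, denote $\partial/\partial z$ and $\partial/\partial\bar z$.

\begin{lemma}\label{almost}
Let $s=(s_i)$ be a smooth nowhere zero vector function, and let $\|s\|^2=\sum|s_i|^2e^{\varphi_i}$ with smooth $\varphi_i$. Put $b=\langle\db s,s\rangle/\|s\|^2$. Then
$$\partial\db\log\|s\|^2\ge\frac{\sum(\partial\db\varphi_i)|s_i|^2e^{\varphi_i}}{\|s\|^2}-\frac{\|\db s\|^2}{\|s\|^2}+2\re\partial b.$$
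\end{lemma}

\begin{proof}
Let $\nabla s_i=\partial s_i+s_i\partial\varphi_i$ and $\alpha=\langle\nabla s,s\rangle/\|s\|^2$. Then $\partial\log\|s\|^2=\alpha+\bar b$, and
\begin{align*}
\db\alpha&=\frac{\langle\db\nabla s,s\rangle+\|\nabla s\|^2}{\|s\|^2}-\alpha(\bar\alpha+b),\\
\partial b&=\frac{\langle\nabla\db s,s\rangle+\|\db s\|^2}{\|s\|^2}-b(\alpha+\bar b).
\end{align*}
Now $\partial\db\log\|s\|^2=(\db\alpha-\partial b)+2\re\partial b$. The result follows from $(\db\nabla-\nabla\db)s_i=(\partial\db\varphi_i)s_i$ and $|\alpha|\le\|\nabla s\|/\|s\|$.
\end{proof}

\noindent{\bf B. The speed of the base map}. Cover $B$ by finitely many small charts with the following two properties. The coordinates are bounded rational functions, written as quotients of sections of an ample bundle with non-vanishing denominators. In each chart $\Sigma$ is a union of coordinate hyperplanes.

Discard the quotients whose numerator or denominator vanishes identically along $a$. Let $\psi_1,\dots,\psi_m$ be the compositions of the others with $a$. Let $Z_a$ be the sum of the zero divisors of their numerators and denominators along $a$; its support contains $a^{-1}(\Sigma)$. Put
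$$\sigma^2=\sum_i\frac{|\psi_i'/\psi_i|^2}{1+\log^2|\psi_i|}.$$
The measure $|w|^{-2}(1+\log^2|w|)^{-1}dA(w)$ is finite. Integrating the First Main Theorem against it, as in \cite[Theorem 5.1]{RS}, we get
\begin{equation}\label{Ts}
T_\sigma(r)+N(r,Z_a)\le CT_a(r)+O(1).
\end{equation}
Clearly $|da|\le C\sigma$. If $\tau$ is a unit times a monomial in the coordinates defining $\Sigma$, and $|\tau|<1/4$, then along $a$
\begin{equation}\label{tau}
|\tau'/\tau|\le C\sigma\,\big|\log|\tau|\big|.
\end{equation}

\medskip
\noindent{\bf C. The vertical derivative}. Smooth objects on $X$ are restrictions of smooth objects under local embeddings. We fix a smooth metric on $L$. Over $X^0$ the bundle $L^{-1}$ is the tangent bundle of the fibers.

Cover $X$ by finitely many small charts $U_\alpha$ of the three types below. Each carries a frame $e_\alpha$ of $L^{-1}$ and a form $\vartheta_\alpha$, and $b$ denotes the point of $B$.
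\begin{itemize}
\item[I.] Coordinates $(b,x)$, no point of $D$: $e_\alpha=\partial_x$ and $\vartheta_\alpha=dx$.
\item[II.] Coordinates $(b,x)$ with $D=\{x=0\}$: $e_\alpha=x\partial_x$ and $\vartheta_\alpha=dx/x$.
\item[III.] A neighborhood $\{xy=\tau(b),\ |x|,|y|<1/2\}$ of a node, with no point of $D$: $e_\alpha=x\partial_x-y\partial_y$ and
$$\vartheta_\alpha=\frac{dx}x-\frac{\log|x|}{\log|\tau|}\frac{d\tau}\tau=-\frac{dy}y+\frac{\log|y|}{\log|\tau|}\frac{d\tau}\tau.$$
\end{itemize}
In type III, $\tau$ vanishes only on $\Sigma$, so (\ref{tau}) applies. In all cases $\vartheta_\alpha(e_\alpha)=1$. Let $(\chi_\alpha)$ be a smooth partition of unity subordinate to the cover. On $F^{-1}(X^0)$ define
$$w_\alpha=\vartheta_\alpha(F'),\qquad v_\alpha=w_\alpha e_\alpha,\qquad v=\sum_\alpha(\chi_\alpha\circ F)v_\alpha.$$
Thus $v$ is a smooth section of $F^*L^{-1}$.

\begin{lemma}\label{vert}
There is a constant $C$, depending only on the family, such that
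$$|dF|\le C(|v|+\sigma),\qquad|\db v|\le C\sigma(|v|+\sigma).$$
\end{lemma}

\begin{proof}
Write $F'=v_\alpha+\xi$, so that $\vartheta_\alpha(\xi)=0$ and $d\pi(\xi)=a'$. In types I and II, $dx(\xi)=0$. In type III,
$$dx(\xi)=x\log|x|\,\frac{\tau'/\tau}{\log|\tau|},$$
and likewise for $y$. By (\ref{tau}), $|\xi|\le C\sigma$ in all cases. Hence $|dF|\le C(|v_\alpha|+\sigma)$.

Next we show that $v_\beta-v_\alpha=\vartheta_\beta(\xi)e_\beta$ is $O(\sigma)$ on the intersection of the supports of $\chi_\alpha$ and $\chi_\beta$. By compactness we may argue near one point of $X$.

If the point is neither a node nor on $D$, this follows from $|\xi|\le C\sigma$ and (\ref{tau}). In type III one uses the expression of $\vartheta_\beta$ in the variable which does not vanish at the point.

At a point of $D$ we have $x_\beta=ux_\alpha$ with a unit $u$. Then $\vartheta_\beta(\xi)=du(\xi)/u=O(\sigma)$.

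At a node, two local presentations differ by units, up to exchanging $x$ and $y$ (see \cite{Kato}). So $x_\beta/x_\alpha$ and $\tau_\beta/\tau_\alpha$ are units, and their logarithmic derivatives along $\xi$ are $O(\sigma)$. Moreover
$$\frac{\log|x_\beta|}{\log|\tau_\beta|}-\frac{\log|x_\alpha|}{\log|\tau_\alpha|}=O\Big(\frac1{|\log|\tau_\alpha||}\Big).$$
By (\ref{tau}) we again get $\vartheta_\beta(\xi)=O(\sigma)$.

It follows that $|v-v_\alpha|\le C\sigma$ on the support of $\chi_\alpha$, which proves the first inequality.

In types I and II, $w_\alpha$ is holomorphic. In type III, differentiation gives
$$\db\,\frac{\log|x|}{\log|\tau|}=\frac{\overline{w_\alpha}}{2\log|\tau|},\qquad\text{so}\qquad\db w_\alpha=-\frac{\tau'/\tau}{2\log|\tau|}\,\overline{w_\alpha}.$$
Thus $|\db v_\alpha|\le C\sigma|v_\alpha|$. The second inequality now follows from
$$\db v=\sum_\alpha\db(\chi_\alpha\circ F)(v_\alpha-v)+\sum_\alpha(\chi_\alpha\circ F)\db v_\alpha.\qedhere$$
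\end{proof}

\noindent{\bf D. The proof of Theorem \ref{fam}}. Consider
$$s=(v,\psi_1'/\psi_1,\dots,\psi_m'/\psi_m),\qquad\|s\|^2=|v|^2+\sigma^2.$$
Let $Z$ consist of $F^{-1}(D)$, the support of $Z_a$ and the zeros of $dF$. Off $Z$ the section $s$ is smooth and does not vanish. We apply Lemma \ref{almost} in a local frame of $F^*L^{-1}$.

By Lemma \ref{vert}, $\|\db s\|\le C\sigma\|s\|$, and so $|b|\le C\sigma$. The weights $\varphi_i=-\log(1+\log^2|\psi_i|)$ satisfy $|\partial\db\varphi_i|\le C\sigma^2$. The weight $\varphi_0$ of $v$ satisfies $dd^c\varphi_0=F^*c_1(L)$, so that
$$|\partial\db\varphi_0|\le C|dF|^2\le C\|s\|^2.$$
Consequently
$$(\partial\db\varphi_0)\frac{|v|^2}{\|s\|^2}=\partial\db\varphi_0-(\partial\db\varphi_0)\frac{\sigma^2}{\|s\|^2}\ge\partial\db\varphi_0-C\sigma^2.$$
This is the step at which no multiple of $T_{F,L}$ is lost. We obtain
\begin{equation}\label{key}
dd^c\log\|s\|^2\ge F^*c_1(L)-C\sigma^2dA+\frac2\pi\re(\partial b)\,dA\qquad\text{off }Z.
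\end{equation}

To control $s$ near $Z$ and on circles, we claim that
\begin{equation}\label{ld}
\|s\|\le C\sum_j|G_j'/G_j|,
\end{equation}
where the $G_j\not\equiv0$ are finitely many compositions of rational functions on $X$ with $F$. Taking affine coordinates and the $\psi_i$ among the $G_j$, we bound $|dF|$, $\sigma$ and $|\tau'/\tau|$ in this way. For type II we add local algebraic equations of $D$. In type III,
$$|w_\alpha|\le\min(|x'/x|,|y'/y|)+|\tau'/\tau|\le\frac{|x'|+|y'|}{|x|+|y|}+|\tau'/\tau|.$$
The ideal $(x,y)$ defines the singular locus of $\pi$, so it is generated by rational functions $g_i$ regular on the chart. Writing $x$ and $y$ as combinations of the $g_i$ gives
$$|x'|+|y'|\le C\sum|(g_i\circ F)'|+C|dF|\sum|g_i\circ F|.$$
Since $|g_i|\le C(|x|+|y|)$, the claim follows.

By (\ref{ld}) and Lemma \ref{vert}, $c|dF|\le\|s\|\le C/|z-z_0|$ near each $z_0\in Z$. If $z_0$ lies neither in $F^{-1}(D)$ nor in $Z_a$, then $\|s\|\le C|dF|$ near $z_0$. We may therefore integrate (\ref{key}) over admissible domains and apply Lemma \ref{flux} with $u=\log\|s\|$, $\beta=C\sigma$ and $n=0$. We take $k=-1$ on $F^{-1}(D)\cup Z_a$ and $k=\ord dF$ elsewhere.

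At a point of $Z_a$ we have $\ord dF\le\ord da\le Z_a(z_0)$. With (\ref{Ts}) we get
$$T_{F,L}+N_0\le\Nb_F(r,D)+CT_a+\M_r(\log\|s\|)+C\int_{r_0}^r\M_t(\sigma)\,dt+O(1).$$
The last integral vanishes if $a$ is constant. Otherwise $1+T_\sigma\le CT_a$ for $r$ near $R$, with $C$ depending on $a$ only when $T_a$ is bounded. By Lemma \ref{calc}, the integral is at most $C\sqrt{T_a\Lambda}\ \|$.

Finally let $\beta^2=\sum_j|G_j'/G_j|^2/(1+\log^2|G_j|)$. As in (\ref{Ts}), $T_\beta=O(T)$. By (\ref{ld}), the concavity of $\log$ and Lemma \ref{calc},
\begin{align*}
\M_r(\log\|s\|)&\le\tfrac12\log\M_r(\beta^2)+\log\Big(1+\sum_j\M_r\big(|\log|G_j||\big)\Big)+O(1)\\
&\le\log\gamma+O(\log(T\Lambda))\quad\|.
\end{align*}
This proves Theorem \ref{fam}. \qed

\section{Stable families and the Milnor--Wood inequality}

In this section the family is stable. The fibers of $X^0$ are then hyperbolic. Their Poincar\'e metrics define a smooth metric on $L^{-1}|_{X^0}$, whose squared norm we denote by $\rho$. Put $\Theta_\rho=dd^c\log\rho$.

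\medskip
\noindent{\bf A. The circle at infinity}. Let $\Omega$ be a Riemann surface. Let $\lambda|dz|$ be its Poincar\'e metric of curvature $-4$, with $\lambda=0$ if $\Omega$ is not hyperbolic.

\begin{lemma}\label{MW}
Let $F:\Omega\to X^0$ be holomorphic, and let $P\subset\Omega$ be a compact connected surface with smooth, possibly empty, boundary. Then
$$\int_PF^*\Theta_\rho\le\max\{0,-\chi(P)\}+C\int_{\partial P}\lambda|dz|,$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Geodesic rays identify the unit circle in $(F^*L^{-1})_z$ with the circle at infinity of the universal covering of the fiber, based at $F(z)$. The local topological trivializations of the family identify these circles with one another, in a way independent of choices. So the unit circle bundle has a flat structure with group $\mathrm{Homeo}^+(S^1)$. We claim that
\begin{equation}\label{lip}
\text{flat sections turn at speed}\le C\lambda\ \text{relative to the Chern connection.}
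\end{equation}

Since $\lambda$ is the Kobayashi metric, it suffices to prove this at $z=0$ when $\Omega=\D(1)$. By Bers \cite{Be}, the universal coverings of the fibers can be realized as Jordan domains $\Omega_z\subset\PP^1$, with $\Omega_0=\D(1)$. Their boundaries move by a holomorphic motion $w_z$, which gives the flat structure, and $F$ lifts to a holomorphic section. Using M\"obius maps holomorphic in $z$, we arrange that the lift is $0$ and that $w_z$ fixes $\pm1$.

By Montel's theorem there is an absolute constant $c>0$ such that $\partial\Omega_z$ avoids $|w|\le1/2$ for $|z|<c$. Extend $w_z$ by the identity on $|w|\le1/2$, and then to the sphere by Slodkowski's theorem \cite{Sl}. Its Beltrami coefficient is bounded by $k=|z|/c$.

Let $R_z:\Omega_z\to\D(1)$ be the Riemann map with $R_z(0)=0$ and $R_z'(0)>0$. Put $u=R_z\circ w_z$, and extend it to the sphere by reflection. The map $u/u'(0)$ is the member $t=k$ of the holomorphic family with Beltrami coefficients $t\mu_u/k$, normalized to fix $0$ and $\infty$ and to have derivative $1$ at $0$. This family is uniformly bounded on the unit circle for $|t|\le3/4$, and is the identity at $t=0$. By the Schwarz lemma, $|u(\xi)/u'(0)-\xi|\le Ck$ for $|\xi|=1$ and $k\le1/2$. Since $|u(\xi)|=1$ and $u'(0)>0$, we get
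$$|u(\xi)-\xi|+|\log u'(0)|\le C|z|.$$
In the holomorphic frame $\partial_w$, the flat sections have arguments $\arg u(\xi)$, and $\rho$ is a constant times $u'(0)^2$. So at $z=0$ both the speed of the flat sections and the connection form are bounded by $C$. This proves (\ref{lip}).

Let $\delta$ be an oriented closed curve, and choose a unitary frame along it. Let $e(\delta)$ be the translation number of the flat holonomy, minus the total rotation of Chern parallel transport, both measured in full turns. This number is independent of the frame and changes sign with the orientation. By (\ref{lip}), $|e(\delta)|\le C\int_\delta\lambda|dz|$.

Let $P'$ be a pair of pants, and choose a frame over it. By Stokes' theorem, the rotations along $\partial P'$ add up to $\pm\int_{P'}F^*\Theta_\rho$, with a universal sign. The translation number $\mathrm{rot}$ satisfies
$$|\mathrm{rot}(\alpha\beta)-\mathrm{rot}(\alpha)-\mathrm{rot}(\beta)|\le1,$$
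which is the Milnor--Wood inequality \cite{Wo}. Hence
$$\Big|\int_{P'}F^*\Theta_\rho\pm\sum_{\delta\subset\partial P'}e(\delta)\Big|\le1.$$
For a disc or an annulus the same expression is $0$. Cut $P$ into $-\chi(P)$ pairs of pants, or into discs and annuli if $\chi(P)\ge0$. On adding, the interior curves cancel.
\end{proof}

\noindent{\bf B. Comparison with a smooth metric}. By stability, $L^{-1}$ has a smooth metric $h$ such that $c_1(L)=dd^c\log h$ dominates a fixed K\"ahler form on all fibers. Let $g_i$ be sections of an ample Hermitian bundle $H$ which generate the ideal of the union of $D$ and the nodes. Put $\varrho=\sum\|g_i\|^2$, scaled so that $\sup\varrho$ is small. The following estimate is essentially due to Wolpert \cite{Wp}.

\begin{lemma}\label{good}
On $X^0$ we have $c\,h/\log^2\varrho\le\rho\le Ch$.
\end{lemma}

\begin{proof}
The flow of $e_\alpha$ gives, through each point, a disc of fixed radius in the fiber of $X^0$. The Schwarz lemma then gives the upper bound.

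On a fiber of $X^0$, direct computation and $|\log\varrho|\ge1$ give
$$dd^c\log\frac h{\log^2\varrho}\ge c_1(L)-\frac{2c_1(H)}{|\log\varrho|}+\frac{\sqrt{-1}}{\pi\log^2\varrho}\,\frac{\sum\nabla g_i\wedge\overline{\nabla g_i}}\varrho.$$
As $\varrho$ is small, the first two terms are together at least $c_1(L)/2$. This dominates $ch$ away from $D$ and the nodes.

Near a node, write $x$ and $y$ as combinations of the $g_i$ and apply $e_\alpha$. Since $e_\alpha x=x$, $e_\alpha y=-y$, and $e_\alpha$ vanishes at the node, we get $\sum\|\nabla_{e_\alpha}g_i\|^2\ge c\varrho$. The same argument applies near $D$. So the last term dominates $ch/\log^2\varrho$ there.

The metric $h/\log^2\varrho$ thus has curvature $\le-c$ on all fibers. The Ahlfors--Schwarz lemma gives the lower bound.
\end{proof}

\noindent{\bf C. The proofs of Theorems \ref{B} and \ref{alg}}. Let $Z=F^{-1}(X\setminus X^0)$, let $\Omega$ be its complement, and put $u=\frac12\log(h/\rho)\circ F$. On $\Omega$,
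$$F^*c_1(L)=F^*\Theta_\rho+2dd^cu,\qquad-C\le u\le\log|\log\varrho\circ F|+C.$$
In particular $u=o(\log|z-z_0|)$ near each $z_0\in Z$.

For Theorem \ref{alg}, apply Lemma \ref{MW} to $Y$ with small discs around $Z$ removed. Shrink these discs as in the proof of Lemma \ref{flux}, with $k=0$ and $\beta=C\lambda$. The boundary terms have upper limit at most $0$ along the chosen radii, and the theorem follows.

For Theorem \ref{B}, Lemma \ref{MW} verifies the hypothesis of Lemma \ref{flux} with $k=0$, $n=1$ and $\beta=C\lambda$. The concavity of $\log$ and the First Main Theorem give $\M_r(u)\le O(\log T)$. Hence
$$T_{F,L}\le\Nb+C\int_{r_0}^r\M_t(\lambda)\,dt+O(\log T).$$
If $\lambda=0$ we are done. Otherwise $dd^c\log\lambda^2=\frac2\pi\lambda^2dA-[Z]$, and the Green--Jensen formula gives
$$2T_\lambda=\Nb+\M_r(\log\lambda)+O(1).$$
The first inequality of Lemma \ref{calc} yields $T_\lambda\le\Nb+O(\Lambda)\ \|$. Since $\Nb=O(T)$, the second one yields
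$$\int_{r_0}^r\M_t(\lambda)\,dt=O\big(\sqrt{\Nb\Lambda}+\Lambda\big)\quad\|.\qquad\qed$$

\section{Sharpness of the error term}

In this section we prove Theorem \ref{sharp}. We deform an extremal covering by moving one branch value, in such a way that the term $\partial b$ in (\ref{key}) accumulates instead of canceling. The right motion depends on the deformed map itself, so we obtain it as a fixed point. We write $\D=\D(1)$, and distances in $\D$ are hyperbolic. The constants $c,C$ do not depend on $n$.

\medskip
\noindent{\bf A. Deformations of a covering}. Fix distinct $a_1,a_2,a_3\in\C^*$. Let $p:\D\to\PP^1$ be the universal covering branched to order $3$ over $0,a_1,a_2,a_3$. Its deck group $\Gamma$ is cocompact. Let $\chi$ be a smooth function, equal to $1$ near $0$, with compact support in a disc $V$ around $0$ whose closure avoids $a_1,a_2,a_3$. The components $U$ of $W=p^{-1}(V)$ have the same finite diameter, and each contains one point $\zeta_U$ of $p^{-1}(0)$.

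For small $\eta>0$, let $\mathcal K$ be the set of functions $\theta$ on $W$ which are bounded by $\eta$ and $\eta$-Lipschitz on each $U$. It is convex and compact for locally uniform convergence. For $\theta\in\mathcal K$, let $h$ be the quasiconformal automorphism of $\D$, fixing $0$ and $1$, whose Beltrami coefficient is
$$\frac{\theta\,\chi_{\bar w}(p)}{1+\theta\chi_w(p)}\,\frac{\overline{p'}}{p'}\ \text{ on }W,\qquad0\ \text{ elsewhere}.$$
This coefficient is $O(\eta)$ in the local Lipschitz norms, uniformly under automorphisms of $\D$. By the Schauder estimates \cite[Chapter 15]{AIM}, $h$ is a $C^1$ diffeomorphism and depends continuously on $\theta$ in $C^1_{\rm loc}$. The same estimates give the following.

\smallskip
\noindent$(*)$ {\it If $\eta\to0$ along a sequence, and the maps $h$ are composed on both sides with automorphisms of $\D$ so as to fix $0$, then a subsequence converges in $C^1_{\rm loc}$ to a rotation.}
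\smallskip

In particular $h$ is $2$-bi-Lipschitz when $\eta$ is small. Put $G=p\circ h^{-1}$ and $\tau=\theta\circ h^{-1}$. The Beltrami equation for $h$ is equivalent to
\begin{equation}\label{belt}
\db G+\tau\,\db(\chi\circ G)=0.
\end{equation}
Here and below, terms containing $\chi\circ G$ are $0$ outside $h(W)$. Define
$$v=\partial G+\tau\,\partial(\chi\circ G),\qquad\mu=\frac{\db(\chi\circ G)}v,$$
with $\mu=0$ where $d\chi(G)=0$. Then $|v|\asymp|\partial G|$ and $|\mu|\le C$, and $\mu$ is continuous in $(\theta,z)$.

\medskip
\noindent{\bf B. The moving target}. For $k\ge1$ let $N_k=2^{nk}$ and
$$\mathcal R_k=\{z\ |\ |z|^{N_k}\ge3/4,\ |z|^{N_{k+1}}\le1/8\}.$$
These rings have width $\asymp n$, and the gaps between them have bounded width. The disc $|z|<r$ contains $\ell(r)/(n\log2)+O(1)$ of them.

Let $\mathcal B$ be the closed unit ball of $H^\infty(\D)$, and let $\rho_k=1-1/N_{k+1}$. For $b=(b_k)\in\mathcal B^{\mathbb N}$ put $\tilde b_k(z)=b_k(\rho_kz)$ and
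$$a_b=\epsilon\sum_{k\ge1}z^{N_k}\tilde b_k\prod_{j>k}(1-4z^{N_j})^{-1}.$$
Here $\epsilon$ is a small fixed multiple of $\eta$. Multiplying by $\prod_{j\ge1}(1-4z^{N_j})$ writes $a_b$ as a quotient of two holomorphic functions. Both are bounded by $C^k$ on $|z|\le1-1/N_k$. Therefore
\begin{equation}\label{Ta}
T_{a_b}(r)\le C\ell(r)/n+O(1).
\end{equation}

On $\mathcal R_k$ we have $|1-4z^{N_j}|\ge2$ for $j\le k$. The product over $j>k$ is $1+O(|z|^{N_{k+1}})$, with derivative $O(N_{k+1}|z|^{N_{k+1}-1})$. Also $|\tilde b_i'|\le\min\{N_{i+1},(1-|z|)^{-1}\}$. Thus the terms of index $i<k$ and their derivatives carry a factor $2^{i-k}$, while those of index $i>k$ carry a factor $|z|^{N_i-1}$. Summing, we find on $\mathcal R_k$
$$|a_b|\le C\epsilon,\qquad|a_b'-\epsilon z^{N_k}\tilde b_k'|\le C\epsilon\big(N_k+N_{k+1}|z|^{N_{k+1}-1}\big).$$
The ring has Euclidean area $O(1/N_k)$, so
\begin{equation}\label{err}
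\int_{\mathcal R_k}|a_b'-\epsilon z^{N_k}\tilde b_k'|\,dA\le C\epsilon.
\end{equation}

\begin{lemma}\label{gain}
There is $c>0$ such that, for $\eta$ small and $n$ large, the following holds. For all $\theta\in\mathcal K$ and $k\ge1$ there is $b_k\in\mathcal B$ with
\begin{equation}\label{good-b}
\re\Phi_k(b_k)\ge c\sqrt n,\qquad\text{where }\ \Phi_k(b_k)=\frac1\pi\int_{\mathcal R_k}z^{N_k-1}\mu\,\tilde b_k'\,dA.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_0=\chi_{\bar w}\,d\bar w/dw$. For an automorphism $\alpha$ of $\D$ put
$$J(\alpha)=\int_\D(p\circ\alpha)^*\mu_0\,dA=\int_\D p^*\mu_0\cdot\big((\alpha^{-1})'\big)^2dA.$$
The number $|J(\alpha)|$ depends only on the $\Gamma$-orbit of $\alpha(0)$.

We first show that $J\not\equiv0$. Otherwise $p^*\mu_0$ would annihilate all the functions $(1-\bar\zeta z)^{-4}$, and hence all integrable holomorphic functions on $\D$. The Poincar\'e series operator is surjective \cite{Kra}, so $\mu_0$ would annihilate $dw^2/(w\prod_{j\le3}(w-a_j))$. But by the Cauchy--Pompeiu formula this pairing has modulus $\pi/|a_1a_2a_3|$. We fix $\zeta_*=\alpha(0)$ with $J(\alpha)\ne0$.

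Consider the holomorphic function
$$H(\zeta)=\frac1\pi\int_{\mathcal R_k}z^{N_k-1}\mu(z)\frac\zeta{(1-z\zeta)^2}\,dA(z).$$
For $z_0\in\D$ and $A(z)=(z-z_0)/(1-\bar z_0z)$ we have
$$(1-|z_0|^2)^2H''(\bar z_0)=\frac1\pi\int_{\mathcal R_k}z^{N_k-1}(4z+2z^2\bar z_0)\,\mu(z)A'(z)^2\,dA.$$
Take $z_0\in h(\Gamma\zeta_*)$ at distance at least $d$ from the complement of $\mathcal R_k$, and make the change of variable $A$.

Suppose that $\eta\to0$ and $d\to\infty$, with $n,k,\theta$ arbitrary. In the new variable the rings exhaust $\D$. Along a subsequence, the factor $z^{N_k-1}(4z+2z^2\bar z_0)$ tends to a constant of modulus $6$. By $(*)$, the transform of $\mu$ tends boundedly to $(p\circ\alpha)^*\mu_0$, for some $\alpha$ with $\alpha(0)=\zeta_*$. By dominated convergence, there are $d$ and $c>0$ such that, for small $\eta$,
$$(1-|z_0|^2)^2|H''(\bar z_0)|\ge c$$
at all these points $z_0$.

Let $H_1(\zeta)=H(\rho_k\zeta)$. By Cauchy's estimate, the integral of $|H_1'|^2dA$ over the unit ball centered at $\bar z_0/\rho_k$ is at least $c$. Every point of $\D$ is at bounded distance from $h(\Gamma\zeta_*)$. So for large $n$, each Stolz region of a suitable fixed aperture contains at least $cn$ disjoint such balls. The Lusin area function of $H_1$ is therefore at least $c\sqrt n$ everywhere on the circle. By the Marcinkiewicz--Zygmund theorem \cite[Chapter XIV]{Zy}, $\|H_1\|_{H^{1/2}}\ge c\sqrt n$.

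On the other hand, $H_1(\zeta)$ is the value of $\Phi_k$ on $z\mapsto(1-z\zeta)^{-1}$. By the Hahn--Banach theorem, $H_1$ is the Cauchy transform of a measure on the circle of mass at most $\sup_{\mathcal B}|\Phi_k|$. Kolmogorov's inequality \cite[Chapter VII]{Zy} gives $\|H_1\|_{H^{1/2}}\le C\sup_{\mathcal B}|\Phi_k|$, and the lemma follows.
\end{proof}

\noindent{\bf C. The proof of Theorem \ref{sharp}}. Fix $\eta$ as in Lemma \ref{gain}, and let $d_0=2\operatorname{diam}U+1$. Choose a continuous function $\kappa:\D\to[0,1]$ which vanishes within distance $d_0$ of the complement of $\bigcup\mathcal R_k$, and equals $1$ at distance at least $d_0+1$ from it. Put $\kappa_U=\kappa(h(\zeta_U))$.

To $\theta\in\mathcal K$ we associate the set of all functions
$$\theta'=\kappa_U\cdot a_b\circ h\quad\text{on each }U,$$
where $b$ satisfies (\ref{good-b}) for every $k$. If $\kappa_U>0$, the $1$-neighborhood of $h(U)$ lies in a ring, where $|a_b|\le C\epsilon$. Cauchy's estimate then gives $\theta'\in\mathcal K$, provided that $\epsilon/\eta$ is a small enough constant.

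The set of these $\theta'$ is non-empty by Lemma \ref{gain}. It is convex because $a_b$ is linear in $b$. The correspondence has a closed graph, since $\mathcal B^{\mathbb N}$ is compact and $h,\mu$ depend continuously on $\theta$. By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, it has a fixed point $\theta$. Let $a_4=a_b$ for the corresponding $b$.

Now $\tau=\kappa_Ua_4$ is holomorphic on each $h(U)$. By (\ref{belt}), the function
$$f=G+\tau\,\chi\circ G$$
is meromorphic on $\D$. We have $v=f'-\tau'\chi\circ G$, and so $\db v=-\tau'\mu v$.

Let $Z=h(p^{-1}\{0,a_1,a_2,a_3\})$. The function $v$ has double zeros on $Z$, double poles at the poles of $f$, and no other zeros or poles. It is meromorphic near all these points. Since $h$ is bi-Lipschitz and $\Gamma$ is cocompact,
\begin{equation}\label{size}
\frac{|v|(1-|z|^2)}{1+|f|^2}\asymp\min\{1,\mathrm{dist}(z,Z)\}^2.
\end{equation}
Together with $|\tau'|\le C/(1-|z|)$, this gives $T_f=O(\ell)$. The set $Z$ is uniformly separated, so the logarithm of the right side of (\ref{size}) has bounded means on the circles $|z|=r$. Hence $\M_r(\log|v|)=\ell+2m_f(r,\infty)+O(1)$.

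The formulas of Jensen and Cauchy--Pompeiu give
$$\M_r(\log|v|)=2\Nb(r,Z)-2N_f(r,\infty)-\re\frac1\pi\int_{|z|<r}\tau'\mu\,\frac{dA}z+O(1).$$
Therefore
\begin{equation}\label{ident}
2\Nb(r,Z)=2T_f(r)+\ell(r)+\re\frac1\pi\int_{|z|<r}\tau'\mu\,\frac{dA}z+O(1).
\end{equation}

On the support of $\mu$ we have $\tau=a_4$, except within a bounded distance of the boundaries of the rings. There $|\tau'|+\epsilon|\tilde b_k'|\le C\epsilon/(1-|z|)$, which contributes $O(\epsilon)$ for each ring. By (\ref{err}) and (\ref{good-b}), each complete ring thus contributes at least $\epsilon(c\sqrt n-C)$ to the integral term of (\ref{ident}). The last, incomplete, ring contributes $O(1)$.

Every point of $Z$ is a triple zero of some $f-a_j$, except possibly the points $h(\zeta_U)$ with $\kappa_U<1$. These are uniformly separated and lie within a bounded distance of the gaps, so their counting function is at most $C\ell/n+O(1)$. Consequently, for large $n$,
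$$\sum_{j=1}^4(N_f-\Nb_f)(r,a_j)\ge2T_f(r)+\Big(1+\frac c{\sqrt n}\Big)\ell(r)-O(1).$$
Here $f\not\equiv a_4$, because $f$ has poles in the rings and $a_4$ does not. Also $a_4\not\equiv a_j$ for $j\le3$, because $a_4(0)=0$. The First Main Theorem gives $\sum_jN_f(r,a_j)\le4T_f+T_a+O(1)$. With (\ref{Ta}) we obtain the inequality of the theorem, after decreasing $c$. That inequality also gives $2T_f\ge\ell-O(1)$, so $T_f\asymp\ell$. \qed

\end{document}
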